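\documentclass{amsart}
\usepackage[a4paper,margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem*{claim*}{Claim}

\title[Finitely presented pro-$p$ groups inside simple groups]{Finitely presented pro-$p$ groups as open subgroups of compactly generated simple groups}
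\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which finitely generated pro-$p$ groups are open subgroups of compactly generated simple locally compact groups.
For every prime $p$, we construct $2^{\aleph_0}$ such simple groups, no two of them locally isomorphic, each with a finitely presented open pro-$p$ subgroup.
The continuum of local isomorphism classes found recently by Castellano et al.\ has infinitely generated compact open subgroups.
Our examples come from a classification: apart from the dihedral group, a nontrivial free pro-$p$ product of finite, procyclic and finitely generated one-ended groups is locally isomorphic to a compactly generated simple group if and only if every factor is expansive.
We also settle the question for Demushkin groups.
In particular, every hyperbolic pro-$p$ surface group occurs.
The proofs produce, from finitely many commensurations, twists supported on a single sheet of an arbitrarily deep covering.
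\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Fix a prime number $p$, and let $\cS$ be the class of nondiscrete, compactly generated, topologically simple groups that are totally disconnected and locally compact [``tdlc'' for short].
Two tdlc groups are \emph{locally isomorphic} if they have isomorphic open subgroups.
A local isomorphism class is thus a commensurability class of profinite groups, and it takes the place of the Lie algebra of a Lie group.
The problem of deciding which profinite groups arise from simple groups, and from $\cS$ in particular, was raised by Barnea, Ershov and Weigel \cite{BEW}.
This paper treats it for finitely generated pro-$p$ groups.

One would first like to know how many classes arise.
Smith \cite{Smi} showed that $\cS$ has $2^{\aleph_0}$ isomorphism classes, and Caprace asked whether it has uncountably many local isomorphism classes [cf.\ \cite{CM}, Problem 20.5.1].
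This was answered recently.

\begin{thma}[\cite{Ten}]\label{A}
There are $2^{\aleph_0}$ local isomorphism classes of groups in $\cS$.
\end{thma}

The compact open subgroups in \cite{Ten} are, up to commensurability, infinitely iterated wreath products.
Infinitely many of their layers have a quotient of order $p$, so they are not finitely generated.
By contrast, the simple groups attached to algebraic groups over local fields have finitely generated open pro-$p$ subgroups.
Theorem \ref{A} leaves open whether the members of $\cS$ with this finiteness property fall into countably many local isomorphism classes, and to our knowledge only countably many such classes were known.
Our first main result is that even finite presentability does not force countability.

\begin{thma}\label{B}
For every prime $p$, there are $2^{\aleph_0}$ abstractly simple groups in $\cS$, no two of them locally isomorphic, each of which has an open subgroup that is a torsion-free pro-$p$ group with $8$ generators and $3$ relations.
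\end{thma}

Wreath products are of no use here, and we work inside abstract commensurators instead.
The closest earlier result in that direction is due to Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel.

\begin{thma}[\cite{Six}, Theorem H]\label{C}
Let $F$ be a free pro-$p$ group of finite rank at least $3$.
There is an ascending sequence of compactly generated open subgroups $L_n \supset F$ of the commensurator of $F$ with the following properties.
The normal cores $K_n$ of $F$ in $L_n$ have trivial intersection, and each $F/K_n$ is an open subgroup of an abstractly simple group in $\cS$.
\end{thma}

The cores $K_n$ are not determined in \cite{Six}, so neither is the local structure of the resulting simple groups.
To prescribe the local structure, one has to kill the core with finitely many commensurations.
For groups with relations this is not always possible.
Let us call a profinite group \emph{expansive} if it has an open subgroup that embeds as a compact open subgroup with trivial normal core in some compactly generated tdlc group [compare \cite{CRW}].
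Finite groups and $\Z_p$ are expansive, as are many solvable groups.
Let us call a pro-$p$ group \emph{one-ended} if it is infinite and none of its open subgroups is procyclic or a nontrivial free pro-$p$ product.
Theorem \ref{B} is deduced from the following result.

\begin{thma}\label{D}
Let $P_1,\dots,P_k$ be nontrivial finitely generated pro-$p$ groups.
\begin{enumerate}
\item[(1)] If every $P_i$ is expansive and $F$ is free pro-$p$ of finite rank at least $5$, then $P_1\amalg\dots\amalg P_k\amalg F$ is an open subgroup of an abstractly simple group in $\cS$.
\item[(2)] Suppose that $k\ge 2$, that each $P_i$ is finite, procyclic or one-ended, and that $U=P_1\amalg\dots\amalg P_k$ is not $\Z/2\amalg\Z/2$.
Then $U$ is locally isomorphic to a group in $\cS$ if and only if every $P_i$ is expansive.
\end{enumerate}
\end{thma}

Assertion (2) covers every torsion-free finitely generated pro-$p$ group that splits as a free product [cf.\ Remark \ref{rem:scope}].
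The case where all the factors are $\Z_p$, which is the subject of \cite{Six}, Question 1, is not excluded, but our concern is with groups that have relations.

Here is an outline of the proof of (1).
As in \cite{Six}, the simple group is generated by automorphisms of open subgroups.
A Nielsen automorphism of three free generators lifts to any covering in which these generators lift to loops, and it may be applied on some sheets and not on others.
The commutator of two such twists is supported on the intersection of their supports.
Hence the supports available in a given group of commensurations form a Boolean algebra.
Expansivity allows finitely many commensurations to make this algebra separate the points of each $P_i$.
A twist on one sheet then yields all Nielsen automorphisms of the covering, and these leave no room for a normal subgroup.
Commutators and expansivity are combined in a similar way in the work of Matui \cite{Mat} and Nekrashevych \cite{Nek} on finite generation of topological full groups.

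The method also applies to some one-ended groups, with Dehn twists in place of Nielsen automorphisms.
This gives our last main result.

\begin{thma}\label{E}
The pro-$p$ completion of the fundamental group of a closed orientable surface of genus at least $2$ is an open subgroup of an abstractly simple group in $\cS$.
Moreover, an infinite Demushkin group is locally isomorphic to a group in $\cS$ if and only if its rank is at least $3$ and its orientation character has finite image.
\end{thma}

Theorems \ref{B} and \ref{D} are proved in \S1, and Theorem \ref{E} in \S2.

\setcounter{section}{-1}

\section{Notational conventions}

\noindent{\bf Pro-$p$ groups}.
Generators and relations of pro-$p$ groups are meant topologically, and $\Phi(V)$ is the Frattini subgroup of $V$.
We write $F(T)$ for the free pro-$p$ group on a finite set $T$.
A profinite group is \emph{slim} if every open subgroup has trivial centralizer.
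\vspace{0.3cm}

\noindent{\bf Free products}.
The symbol $\amalg$ denotes the free pro-$p$ product.
Let $U=P_1\amalg\dots\amalg P_k$ be finitely generated. We use three standard facts.
\begin{enumerate}
\item[(F1)] An open subgroup $V$ is the free product of the groups $V\cap gP_ig^{-1}$, where $1\le i\le k$ and $g$ runs over representatives of $V\backslash U/P_i$, and of a free group of rank
\[
1+(k-1)[U:V]-\textstyle\sum_i |V\backslash U/P_i|
\]
[cf.\ \cite{RZ}, \S9.1].
Any representatives may be used: replacing the free factors of $V$ by conjugates defines a surjective endomorphism of $V$, and $V$ is Hopfian.
\item[(F2)] A finitely generated closed subgroup of $U$ that is neither isomorphic to $\Z_p$ nor a nontrivial free product is conjugate into some $P_i$ [cf.\ \cite{HR}].
\item[(F3)] If $P_i\cap gP_jg^{-1}\ne1$, then $i=j$ and $g\in P_i$ [cf.\ \cite{RZ}, Theorem 9.1.12].
\end{enumerate}
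By (F3), a free product with at least two factors $\Z_p$ is slim.
\vspace{0.3cm}

\noindent{\bf Commensurators}.
Let $U$ be a slim profinite group.
The group $\Comm(U)$ consists of the isomorphisms between open subgroups of $U$, two of them being identified if they agree on an open subgroup.
Conjugation embeds $U$ in $\Comm(U)$, and $\Comm(U)$ is a tdlc group in which $U$ is compact and open [cf.\ \cite{BEW}].
An automorphism $\varphi$ of an open subgroup $V$ is regarded as an element of $\Comm(U)$. Then $\varphi v\varphi^{-1}=\varphi(v)$ for $v\in V$.
Subgroups of $\Comm(U)$ are abstract subgroups, and they are generated abstractly, unless they are said to be closed.
\vspace{0.3cm}

\noindent{\bf Surfaces}.
Surfaces are connected and oriented, and homeomorphisms preserve orientation.
We use the following facts from \cite{FM}, Chapters 4, 5, 6 and 8.
\begin{enumerate}
\item[(M1)] The mapping class group $\Mod(\Sigma)$ of a compact surface of genus at least $2$, with at most one marked point, is generated by the Dehn twists about nonseparating curves. These twists are all conjugate. The group is finitely generated, and it is perfect if the genus is at least $3$.
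\item[(M2)] Let $\Sigma$ be closed of genus $g\ge2$, and let $\Aut^+(\pi_1\Sigma)$ be the group of orientation-preserving automorphisms. This is the mapping class group of $\Sigma$ with a marked point, its quotient by $\pi_1\Sigma$ is $\Mod(\Sigma)$, and it acts on $H_1(\Sigma,\Z)$ through the whole of $\mathrm{Sp}_{2g}(\Z)$.
\item[(M3)] For such $\Sigma$, the group $\Mod(\Sigma)$ is generated by the twists about the Lickorish curves $a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_{g-1}$. Here $\Sigma$ is viewed as a chain of $g$ handles, $a_j$ and $b_j$ are a meridian and a longitude of the $j$-th handle, and $c_j$ is the band sum of $a_j$ and $a_{j+1}$ along the arc joining consecutive handles.
\end{enumerate}

\section{Twists on sheets of coverings and the simple groups locally isomorphic to free pro-$p$ products}

This section constructs the simple groups of Theorem \ref{D} and shows that expansivity of the factors is necessary. Theorem \ref{B} follows at the end.
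We begin with a lemma that also serves in \S2. Its last part is a form of Higman's commutator argument \cite{Hig}.

\begin{lem}\label{lem:normal}
Let $V$ be a finitely generated slim pro-$p$ group, $L$ a subgroup of $\Comm(V)$ containing $V$, and $N$ a normal subgroup of $L$.
\begin{enumerate}
\item[(1)] If $N\ne1$, then $N\cap V\ne1$.
\item[(2)] If $N\cap V$ is dense in $V$, then $N$ contains the closed commutator subgroup of $V$.
\item[(3)] Suppose that $N\cap V$ is dense in $V$. Let $V'$ be an open normal subgroup of $V$, and let $A\subset L$ be a perfect subgroup normalizing $V'$. If $[A,tAt^{-1}]\subset V'$ for some $t\in V$, then $A\subset N$.
\end{enumerate}
\end{lem}

\begin{proof}
A nontrivial $n\in N$ is an isomorphism between open subgroups of $V$ that moves some element $v$. Then $1\ne n(v)v^{-1}\in N\cap V$, which proves (1).

In the situation of (2), the group $N$ contains topological generators $a_1,\dots,a_d$ of $V$.
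Every element of the closed commutator subgroup has the form $[v_1,a_1]\cdots[v_d,a_d]$ with $v_j\in V$ [cf.\ \cite{DDMS}, the proof of Proposition 1.19], so it lies in $N$.

For (3), denote images in $L/N$ by bars.
Density gives $\overline{V}=\overline{V'}$. This group is abelian by (2), and it is normalized by $\overline A$.
Since $\bar t\in\overline{V'}$, the hypothesis gives $\overline A=[\overline A,\overline A]\subset\overline{V'}$.
Thus $\overline A$ is abelian and perfect, hence trivial.
\end{proof}

\begin{dfn}\label{dfn:frame}
A \emph{frame} of a pro-$p$ group $U$ consists of a decomposition
\[
U=P_1\amalg\dots\amalg P_k\amalg F(T)\qquad(k\ge0),
\]
a finite set $S$ that is a union of generating sets of the $P_i$, and five distinct letters $x,y,z,s,t\in T$. The $P_i$ may be trivial.
Given a frame, let $E(U)\subset\Aut(U)$ be generated by the following finitely many automorphisms, each of which fixes all the other letters and factors:
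\begin{itemize}
\item $b\mapsto ba$ and $b\mapsto ab$, for $b\in T$ and $a\in S\cup(T\setminus\{b\})$;
\item conjugation of one factor $P_i$ by a letter of $T$.
\end{itemize}
Those of the first kind with $a\in T$ are the \emph{Nielsen automorphisms}.
For $b\in T$, let $U_b$ be the kernel of the homomorphism $U\to\Z/p$ that sends $b$ to $1$ and kills the other letters and the $P_i$.

Put $X=\{x,y,z\}$ and $F=F(X)$, and let $Y$ be the closed subgroup generated by the $P_i$ and $T\setminus X$, so that $U=Y\amalg F$.
Let $\cA\subset\Aut(F)$ be generated by the Nielsen automorphisms of $F$.
It is perfect: conjugating $a\mapsto ab$ by $b\mapsto bc$ gives $a\mapsto abc$, so $a\mapsto ac$ is a commutator, and the same holds on the left.
\end{dfn}

\begin{dfn}\label{dfn:twist}
Let $U$ be framed. A subset $B\subset U$ is \emph{admissible} if it is the preimage of a clopen subset of $Y$ under the retraction $U\to Y$ that kills $F$.
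Choose an open normal subgroup $V\supset F$ of $U$ with $VB=B$. By (F1),
\[
V=(V\cap Y)\amalg\coprod_g gFg^{-1},
\]
where $g\in Y$ runs over representatives of $U/V$.
For $\varphi\in\cA$, let $\varphi_B$ be the automorphism of $V$ that is the identity on $V\cap Y$ and satisfies
\[
\varphi_B(gug^{-1})=\begin{cases} g\varphi(u)g^{-1}&(g\in B)\\ gug^{-1}&(g\notin B)\end{cases}\qquad(u\in F).
\]
This formula then holds for every $g\in Y$, so $\varphi_B\in\Comm(U)$ does not depend on the choices.
We call $\varphi_B$ a \emph{twist supported on $B$}, and we write $\cA_B$ for the group of these twists.
\end{dfn}

The map $\varphi\mapsto\varphi_B$ is a homomorphism, and $\cA_U\subset E(U)$.
If $B$ and $B'$ are disjoint, then $\cA_B$ commutes with $\cA_{B'}$, and $\varphi_{B\cup B'}=\varphi_B\varphi_{B'}$.
For arbitrary admissible $B$, $B'$ and for $g\in Y$, we have
\begin{equation}\label{eq:twist}
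[\varphi_B,\psi_{B'}]=[\varphi,\psi]_{B\cap B'},\qquad g\varphi_Bg^{-1}=\varphi_{gB}.
\end{equation}
Since $\cA$ is perfect, a group containing $\cA_B$ and $\cA_{B'}$ contains $\cA_{B\cap B'}$.
So for any subgroup $L\supset\cA_U$ of $\Comm(U)$, the admissible sets $B$ with $\cA_B\subset L$ form a Boolean algebra.

The next lemma passes from twists on single sheets to all Nielsen automorphisms of a covering.

\begin{lem}\label{lem:descent}
Let $U$ be framed, with every $P_i$ finite.
Let $V$ be an open normal subgroup that contains $x,y,z,s$ and meets every $P_i$ trivially.
Then $V$ has a frame with $k=0$ and with the same letters $x,y,z,s$, such that the following hold.
\begin{enumerate}
\item[(1)] The group $E(V)$ lies in the subgroup of $\Aut(V)$ generated by the $\cA_{gV}$, for $g\in U$, and by the restrictions of the elements of $E(U)$ that preserve $V$.
\item[(2)] We have $V_s=V\cap U_s$, and the frames of $U$ and $V$ define the same twists supported on this subgroup.
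\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma\subset U$ be the abstract free product of the $P_i$ and the free group on $T$, and put $\Omega=U/V$.
Consider the graph $\Delta$ with vertex set $\Omega\sqcup\bigsqcup_i\Omega/P_i$ that has, for each $g\in\Omega$, an edge labelled $b$ from $g$ to $gb$ for each $b\in T$, and an edge labelled $i$ from $gP_i$ to $g$ for each $i$.
It is the quotient of a Bass--Serre tree of $\Gamma$ by the free action of $\Gamma\cap V$.
Thus $\Gamma\cap V=\pi_1(\Delta,1)$, and $V$ is the pro-$p$ completion of this free group.

A word $w$ in the $P_i$ and $T^{\pm1}$ determines a path $w_g$ starting at any given $g\in\Omega$; an element $q\in P_i$ is read from a vertex $h$ as the path $h,hP_i,hq$.
Every path between vertices of $\Omega$ arises in this way, and $w_g$ is closed exactly when $w\in V$.
The edges labelled $x,y,z,s$ are loops.

Let $e$ be an oriented edge, and let $\ell$ be a closed path at its end that does not traverse $e$ in either direction.
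Write $\langle e;\ell\rangle$ for the automorphism of the fundamental groupoid of $\Delta$ that sends $e$ to $e\ell$ and fixes the other edges.
If $h$ is an automorphism that fixes the vertices and $e$, and sends the other edges to paths avoiding $e$, then
\begin{equation}\label{eq:slide}
h\langle e;\ell\rangle h^{-1}=\langle e;h(\ell)\rangle;\qquad\text{moreover,}\qquad\langle e;\ell\rangle\langle e;\ell'\rangle=\langle e;\ell\ell'\rangle.
\end{equation}
Let $\cD$ be the group of vertex-fixing automorphisms of the groupoid that induce on $V$ an element of the subgroup described in (1).
For distinct $a,c\in X$, the element $\langle a_g;c_g\rangle$ induces a twist supported on the coset $g$, so it lies in $\cD$.

Let $e$ be an oriented edge ending at a vertex $g\in\Omega$, and let $c\in X$ differ from its label.
Choose $a\in X$ different from $c$ and from that label.
At each $g'\in\Omega$ there ends exactly one oriented edge $e'$ with the same label and direction as $e$. Let $m$ be the product of the commuting elements $\langle e';a_{g'}\rangle$.
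Then $m\in\cD$, because it induces the restriction of $b\mapsto ba$ or $b\mapsto a^{-1}b$ if the label is $b\in T$, and of the conjugation of $P_i$ by $a^{-1}$ if the label is $i$.
By \eqref{eq:slide}, the conjugate of $m$ by $\langle a_g;c_g\rangle$ is $m\langle e;c_g\rangle$. Hence
\[
\langle e;c_g\rangle\in\cD.
\]

Next, let $a'\in X\setminus\{c\}$, and let $\ell=w_g$ be a closed path that avoids $e$, where $w$ involves neither $a'$ nor $c$.
The automorphism $a'\mapsto a'w$ lies in $E(U)$ and preserves $V$, and it is induced by $\prod_{g'}\langle a'_{g'};w_{g'}\rangle$.
Conjugating $\langle c_g;a'_g\rangle$ by this product gives $\langle c_g;a'_g\ell\rangle$, so $\langle c_g;\ell\rangle\in\cD$.
Conjugating $\langle e;c_g\rangle$ by the latter gives $\langle e;c_g\ell\rangle$. Hence
\begin{equation}\label{eq:allslides}
\langle e;\ell\rangle\in\cD.
\end{equation}

Now choose a maximal tree of $\Delta$. It contains no loops.
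The remaining edges, with their given orientations, end in $\Omega$ and define a basis of $V$ that contains $x,y,z,s$.
Let $e\neq f$ be two of them, and let $\ell$ be the closed path at the end of $e$ formed by $f$ and two paths in the tree.
Choose $c\in X$ different from the labels of $e$ and $f$, and $a'\in X$ different from $c$ and from the label of $f$.
Then \eqref{eq:allslides} yields the Nielsen automorphism $e\mapsto ef$.
The loop $x_1$ may be given either orientation, so we also obtain $x\mapsto fx$.
The moves
\[
(e,x)\to(e,xe)\to(x^{-1},xe)\to(x^{-1},e)
\]
are therefore available for $e\ne x$.
Conjugating by their composite, we obtain all Nielsen automorphisms that change $e$ from those that change $x$.

The loops labelled $s$ at the vertices $g\ne1$ give basis elements conjugate to $s$. Multiply each of them by $s^{-1}$.
This does not change the group generated by the Nielsen automorphisms.
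The resulting basis has at least $|T|$ elements, and we take it as the frame of $V$, with any further element as $t$.
Then (1) holds. Every basis element other than $s$ lies in $U_s$, so $V_s=V\cap U_s$.

It remains to compare the twists. Put $D=V_s$, and let $\varphi_D$ be defined by the frame of $U$.
Let $M\subset D$ be the closed subgroup generated by the $vFv^{-1}$ with $v\in Y\setminus V$.
The basis elements of $V$ outside $X$ generate $Y'=M\cdot(Y\cap V)$.
The twist $\varphi_D$ is the identity on $M$, hence on $Y'\cap D=M\cdot(Y\cap D)$.
If $v'=mv$ with $m\in M$ and $v\in Y\cap V$, then
\[
\varphi_D(v'uv'^{-1})=m\,\varphi_D(vuv^{-1})\,m^{-1}\qquad(u\in F),
\]
and $v'\in D$ if and only if $v\in D$.
So $\varphi_D$ satisfies Definition \ref{dfn:twist} for the frame of $V$.
\end{proof}

\begin{lem}\label{lem:free}
Let $V$ be framed with $k=0$.
A closed subgroup $K\subset V_s$ that is invariant under $E(V)$ and $\cA_{V_s}$ is trivial.
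\end{lem}

\begin{proof}
Let $\Lambda\subset\Comm(V)$ be generated by $E(V)$ and $\cA_{V_s}$. It normalizes $K$.
Call an open subgroup $H\subset V$ \emph{good} if it has a frame with $k=0$ for which $E(H)$ and $\cA_{H_s}$ lie in $\Lambda$.

Let $H$ be good.
The group $E(H)$ contains conjugation by $t$, and the automorphism $(s,t)\mapsto(t,s^{-1})$.
The latter conjugates $\cA_{H_s}$ to $\cA_{H_t}$, so $\Lambda$ contains $\cA_{gH_t}$ for every coset $gH_t$.
By \eqref{eq:twist}, it also contains $\cA_{H_t\cap H_s}$.
Lemma \ref{lem:descent} now shows that $H_t$ is good.
Since $E(H)$ acts on $H/\Phi(H)$ through the special linear group, it permutes the maximal subgroups of $H$ transitively. Transporting the frame of $H_t$, we see that all of them are good.
By induction on the index, every open subgroup of $V$ is good.

Suppose that $K$ is properly contained in an open subgroup $H$.
Its image in $H/\Phi(H)$ is a proper $E(H)$-invariant subspace, so $K\subset\Phi(H)$.
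Thus $K$ is properly contained in every maximal subgroup of $H$.
Starting from $H=V$, we conclude that $K$ lies in every open subgroup.
\end{proof}

For a framed group $U$, put
\[
L_0=\langle U,\ E(U),\ \cA_{U_s}\rangle\subset\Comm(U).
\]
For an open normal subgroup $V$ of $U$, let $J_V$ be the closed normal subgroup of $U$ generated by the $P_i\cap V$.

\begin{prop}\label{prop:key}
Let $V$ be an open normal subgroup of $U$ containing $x,y,z,s$, and let $L\subset\Comm(U)$ be a subgroup containing $L_0$ and $\cA_V$.
If $N$ is a normal subgroup of $L$ with $N\cap U\not\subset J_V$, then $N\supset L_0$.
\end{prop}

\begin{proof}
We first show that $N\cap U\not\subset U_s$. Suppose otherwise.
The group
\[
\overline U=U/J_V=\coprod_i P_i/(P_i\cap V)\ \amalg\ F(T)
\]
inherits a frame, and Lemma \ref{lem:descent} gives a frame of $\overline V=V/J_V$.
Let $K\subset\overline V_s$ be the closure of the image of $N\cap V$.
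Some element of $N\cap U$ has nontrivial image in the slim group $\overline U$. Taking its commutators with $V$, we find that $K\ne1$.

By \eqref{eq:twist}, the group $L$ contains the $\cA_{gV}$ and $\cA_{V\cap U_s}$.
These twists preserve $J_V$, because they fix $J_V\cap Y$ pointwise and $J_V$ is the closed normal closure of $J_V\cap Y$ in $V\cap U_s$.
They induce the corresponding twists of $\overline U$.
Likewise, $E(U)$ preserves $J_V$ and maps onto $E(\overline U)$.
As $N$ is normal in $L$, Lemma \ref{lem:descent} shows that $K$ is invariant under $E(\overline V)$ and $\cA_{\overline V_s}$.
This contradicts Lemma \ref{lem:free}.

The image of $N\cap U$ in $U/\Phi(U)$ is therefore an $E(U)$-invariant subspace containing a vector with nonzero $s$-coordinate.
Applying $s\mapsto sa$, we see that it contains every $a\in S\cup(T\setminus\{s\})$. Applying $x\mapsto xs$, we see that it contains $s$.
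So $N\cap U$ is dense in $U$.
Since $\cA_{U_s}$ commutes with its conjugate by $s$, Lemma \ref{lem:normal}, (3), gives $\cA_{U_s}\subset N$.
The formula $\varphi_U=\prod_{j=0}^{p-1}s^j\varphi_{U_s}s^{-j}$ then gives $\cA_U\subset N$.

Every Nielsen automorphism is conjugate into $\cA_U$ by a signed permutation of $T$ that lies in $E(U)$, so it belongs to $N$.
For $a\in S$, the automorphism $b\mapsto ba$ is a commutator of $b\mapsto bc$ and $c\mapsto ca$ or their inverses, where $c\in T\setminus\{b\}$; the same holds on the left.
Conjugation of $P_i$ by $a\in T$ is the commutator of $c\mapsto ca$ with conjugation of $P_i$ by $c$, where $c\in T\setminus\{a\}$.
Hence $E(U)\subset N$.

Finally, let $a\in S\cup T$ and $\lambda\in\Z_p$. Choose $b\in T\setminus\{a\}$, and let $\varepsilon$ be the automorphism $b\mapsto ba$.
Then $\varepsilon(b^\lambda)b^{-\lambda}$ lies in $N$ and has the same image as $a^\lambda$ in the abelianization of $U$.
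Together with Lemma \ref{lem:normal}, (2), this gives $U\subset N$.
\end{proof}

It remains to make $J_V$ arbitrarily small while keeping $L$ compactly generated. This is where expansivity is used.

\begin{prop}\label{prop:deep}
Let $U$ be framed, with every $P_i$ expansive.
There are finitely many elements $\sigma_j\in\Comm(U)$ and admissible open subgroups $B_j\not\ni t$ such that the group
\[
L=\langle L_0,\ \sigma_jL_0\sigma_j^{-1},\ \cA_{B_j}\ \ (\text{all } j)\rangle
\]
has the following property.
For each $1\ne u\in U$, there is an open normal subgroup $V$ of $U$ containing $x,y,z,s$ with $\cA_V\subset L$ and $u\notin J_V$.
\end{prop}

\begin{proof}
Write $U=Z\amalg F'$, where $F'=F(\{x,y,z,s\})$ and $Z$ is generated by the $P_i$ and the remaining letters. In particular, $t\in Z$.
For a clopen set $C\subset Z$, let $\widetilde C$ be its preimage under the retraction $U\to Z$. This set is admissible.
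The twist $\varphi_{\widetilde C}$ is the identity on an open subgroup of $Z$. On $vF'v^{-1}$, for $v\in Z$, it acts through $\varphi$ (fixing $s$) if $v\in C$, and trivially otherwise. These properties determine it.

We begin by choosing the $\sigma_j$ and $B_j$.
For each $i$, take an open subgroup $P_i^0\subset P_i$ that is compact and open, with trivial core, in a compactly generated tdlc group $H_i$.
Take a finite nonempty symmetric subset of $H_i$ that generates $H_i$ together with $P_i^0$.
For each $h$ in this subset, conjugation by $h$ is an isomorphism
\[
\alpha\colon A=P_i^0\cap h^{-1}P_i^0h\longrightarrow A'=hP_i^0h^{-1}\cap P_i^0.
\]
By (F1), the kernel of the map $Z\to\Z/p^2$ that counts the exponent of $t$ has $P_i$, $tP_it^{-1}$, $t^2P_it^{-2}$ among its free factors, so it maps onto their direct product.
Let $W$ be the preimage of $A\times tAt^{-1}\times t^2A't^{-2}$. By (F1) again,
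\[
W=A\amalg tAt^{-1}\amalg t^2A't^{-2}\amalg W'
\]
for some $W'$, and $W\cap P_i=A$.
Let $\beta\in\Aut(W)$ be the identity on $A$ and $W'$, and let it exchange $tat^{-1}$ and $t^2\alpha(a)t^{-2}$ for $a\in A$.
Choose a set $R\ni1$ of representatives of $W\backslash Z$.
Extend $\beta$ to an automorphism $\sigma$ of
\[
\widetilde W=W\amalg\coprod_{r\in R}rF'r^{-1}
\]
by the identity on the other factors.
Extend it also to a homeomorphism of $Z$ by $\beta(wr)=\beta(w)r$.
Then $\sigma(vfv^{-1})=\beta(v)f\beta(v)^{-1}$ for $v\in Z$ and $f\in F'$, and hence
\begin{equation}\label{eq:sigma}
\sigma\varphi_{\widetilde C}\sigma^{-1}=\varphi_{\widetilde{\beta(C)}}.
\end{equation}
The pairs $(\sigma_j,B_j)$ are the pairs $(\sigma,\widetilde W)$ obtained from all $i$ and $h$.

Let $\cB$ be the Boolean algebra of clopen sets $C\subset Z$ with $\cA_{\widetilde C}\subset L$. Write $v\sim v'$ if no member of $\cB$ separates $v$ from $v'$.
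By \eqref{eq:twist}, this relation is invariant under left translations, so its classes are the left cosets of a closed subgroup $K\subset Z$.
Let $a$ be an element of $S$ or a letter of $Z$. The automorphism that is the identity on $Z$ and conjugation by $a$ on $F'$ lies in $E(U)$, and it conjugates $\varphi_{\widetilde C}$ to $\varphi_{\widetilde{Ca}}$.
Thus $\sim$ is invariant under right translation by $a^{\pm1}$, and $K$ is normal in $Z$.

\begin{claim*}
We have $K\cap P_i=1$ for every $i$.
\end{claim*}

Fix $h,\alpha,W,\beta,\sigma$ as above. Since $W\in\cB$, we have $K\subset W$. Put $K'=\beta^{-1}(K)$.
For $g\in Z$, the element $\sigma g\sigma^{-1}$ lies in $L$. By \eqref{eq:sigma}, the map $\beta(v)\mapsto\beta(gv)$ therefore preserves $\sim$.
If $\kappa\in K'$, then
\[
\beta(\kappa g^{-1})=\beta(\kappa)\beta(g^{-1})\sim\beta(g^{-1}),
\]
because $K$ is normal. Applying that map, we obtain $\beta(g\kappa g^{-1})\sim\beta(1)=1$.
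So $K'$ is also normal in $Z$.

Now let $a\in K\cap P_i$. Then $a\in A$ and $\beta(a)=a$, so $a\in K'$.
Hence $tat^{-1}\in K'$, which means that $t^2\alpha(a)t^{-2}\in K$. Thus $\alpha(a)\in K\cap P_i$.
This holds for every $h$ in the chosen symmetric set, and $K\cap P_i$ is normalized by $P_i^0$.
So $K\cap P_i$ is a normal subgroup of $H_i$ contained in $P_i^0$, and the claim follows.

Given $u\ne1$, choose an open normal subgroup $O$ of $U$ with $u\notin O$.
By the claim and compactness, there is an open normal subgroup $C\supset K$ of $Z$ with $C\cap P_i\subset O$ for all $i$.
Any point of $C$ is separated from any point of $Z\setminus C$ by a member of $\cB$. Both sets are compact, so $C\in\cB$.
Then $V=\widetilde C$ satisfies $\cA_V\subset L$ and $J_V\subset O$.
\end{proof}

We can now prove Theorem \ref{D}, (1).

\begin{thm}\label{thm:simple}
Let $P_1,\dots,P_k$ be finitely generated expansive pro-$p$ groups, and let $T$ be a finite set with at least $5$ elements.
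Then $U=P_1\amalg\dots\amalg P_k\amalg F(T)$ is an open subgroup of an abstractly simple group in $\cS$.
\end{thm}

\begin{proof}
Choose a frame, and let $L$ be as in Proposition \ref{prop:deep}.
It contains $U$ as an open subgroup. It is generated by finitely many conjugates of $U$ and finitely many further elements, so it is compactly generated.

Let $N\ne1$ be a normal subgroup of $L$.
By Lemma \ref{lem:normal}, (1), it contains some $1\ne u\in U$.
Propositions \ref{prop:deep} and \ref{prop:key} give $L_0\subset N$.
In particular $N$ is open, so $L_0\cap\sigma_j^{-1}N\sigma_j$ is an open normal subgroup of $L_0$.
Its intersection with $U$ is not contained in $J_U$, which has infinite index.
Proposition \ref{prop:key}, applied to the group $L_0$ with $V=U$, gives $\sigma_jL_0\sigma_j^{-1}\subset N$.
Finally, the perfect group $\cA_{B_j}$ commutes with its conjugate by $t\in N$, so its image in $L/N$ is trivial.
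Hence $N=L$.
\end{proof}

The converse rests on the following observation.

\begin{prop}\label{prop:necessary}
Let $U=P_1\amalg\dots\amalg P_k$ be finitely generated, with each $P_i$ finite, procyclic or one-ended.
If $U$ is expansive, then every $P_i$ is expansive.
\end{prop}

\begin{proof}
Finite groups are expansive, and so is $\Z_p\subset\Q_p\rtimes p^{\Z}$. Let $P$ be a one-ended factor.
By (F1), an open subgroup of $U$ has a decomposition of the same kind, with an open subgroup of $P$ among its factors.
We may therefore assume that $U$ is compact and open, with trivial core, in a compactly generated tdlc group $G$.

Let $\mathcal X$ be the set of $U$-conjugates of the one-ended factors. Take $A\in\mathcal X$ and $g\in G$.
By (F2), the one-ended group $gAg^{-1}\cap U$ lies in some $A'\in\mathcal X$.
Likewise, $g^{-1}A'g\cap U$ lies in some $A''\in\mathcal X$.
Then $A''$ contains $A\cap g^{-1}Ug$, so $A''=A$ by (F3).
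It follows that $gAg^{-1}\cap U=A'\cap gUg^{-1}$. Thus $gAg^{-1}$ is commensurable with $A'$, and (F3) shows that $A'$ is the only such member of $\mathcal X$.
This defines an action of $G$ on $\mathcal X$ that extends the action of $U$.

Let $H$ be the stabilizer of $P$. By (F3) we have $H\cap U=P$, so $H$ is closed and $P$ is open in $H$.
Since $U$ has finitely many orbits on $\mathcal X$, we can write $G=\bigcup_{j=1}^mUg_jH$.
Thus $H$ is cocompact in $G$, and hence compactly generated [cf.\ \cite{MS}].
Put $P^0=P\cap\bigcap_jg_j^{-1}Ug_j$.
Every $G$-conjugate of the core of $P^0$ in $H$ lies in $U$. This core is therefore trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}, (2)]
A group in $\cS$ is not compact, so its compact open subgroups have trivial core.
Necessity thus follows from Proposition \ref{prop:necessary}.

Conversely, suppose that the $P_i$ are expansive, and let $V$ be an open normal subgroup of $U$.
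By (F1), it is a free product of expansive groups and of a free group of rank
\[
1+[U:V]\Bigl(k-1-\sum_i\frac1{[P_i:P_i\cap V]}\Bigr).
\]
As $U$ is not $\Z/2\amalg\Z/2$, the expression in parentheses is positive for small $V$, and it does not decrease as $V$ shrinks.
So the rank is at least $5$ for small $V$, and Theorem \ref{thm:simple} applies to $V$.
\end{proof}

To obtain a continuum we use a one-parameter family of solvable analytic groups. Such families were used for commensurability questions by Snopce \cite{Sno}, and the group $H_\lambda$ below is a case of \cite{Ten}, Proposition 3.2.

\begin{proof}[Proof of Theorem \ref{B}]
For $0\ne\lambda\in p\Z_p$, let $u\in1+p^2\Z_p$ act on $\Q_p^2$ by $\mathrm{diag}(u,u^\lambda)$, and let $p^{\Z}$ act by scalars. Put
\[
P_\lambda=\Z_p^2\rtimes(1+p^2\Z_p)\ \subset\ H_\lambda=\Q_p^2\rtimes\bigl((1+p^2\Z_p)\times p^{\Z}\bigr).
\]
The group $H_\lambda$ is generated by the compact open subgroup $P_\lambda$ and the scalar $p$.
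The conjugates of $P_\lambda$ under $p^{\Z}$ intersect in $1+p^2\Z_p$. This group acts faithfully on $\Q_p^2$, so it contains no nontrivial normal subgroup of $H_\lambda$.
Hence $P_\lambda$ is expansive.

By Theorem \ref{thm:simple}, the group $U_\lambda=P_\lambda\amalg F(T)$ with $|T|=5$ is open in an abstractly simple group in $\cS$.
The group $P_\lambda$ is torsion-free and has a presentation with $3$ generators and $3$ relations.
So $U_\lambda$ has a presentation with $8$ generators and $3$ relations, and it is torsion-free by (F2).

Suppose that $U_\lambda$ and $U_\mu$ have isomorphic open subgroups.
Then an open subgroup of $P_\lambda$ embeds in $U_\mu$.
It is solvable, torsion-free and not procyclic, so by (F2) it embeds in $P_\mu$.
Both groups are analytic of dimension $3$, so $P_\lambda$ and $P_\mu$ have isomorphic Lie algebras.
In the Lie algebra of $P_\lambda$, any element outside the derived subalgebra acts on that subalgebra with two eigenvalues whose ratio is $\lambda^{\pm1}$.
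Since $\lambda,\mu\in p\Z_p$, we conclude that $\lambda=\mu$.
\end{proof}

\begin{rem}\label{rem:scope}
A finitely generated pro-$p$ group is a free product of finitely many freely indecomposable groups.
If it is torsion-free, then each of these is procyclic or one-ended. Indeed, a finitely generated pro-$p$ group that is virtually a nontrivial free product splits over a finite subgroup \cite{WZ}, and a torsion-free pro-$p$ group that is virtually $\Z_p$ is $\Z_p$.
So the hypothesis on the factors in Theorem \ref{D}, (2), can always be arranged in the torsion-free case.
\end{rem}

\begin{rem}
The expansivity condition is a real restriction.
Let $P$ be an open pro-$p$ subgroup of $\mathrm{SL}_2(\Z_p)$. It is expansive, as one sees from $\mathrm{PSL}_2(\Q_p)$, so $P\amalg P$ is locally isomorphic to a group in $\cS$.
Let $P'$ be an open pro-$p$ subgroup of the norm one group of the quaternion division algebra over $\Q_p$.
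The automorphism group of its Lie algebra is compact, so it preserves a lattice $\mathfrak l$.
In any compactly generated group locally isomorphic to $P'$, the subgroups $\exp(p^n\mathfrak l)$ are then normal for large $n$.
So $P'$ is not expansive, and $P'\amalg P'$ is not locally isomorphic to any group in $\cS$.
\end{rem}

\section{Dehn twists and the simple groups locally isomorphic to Demushkin groups}

This section proves Theorem \ref{E}.
Let $\pi$ be the fundamental group of a closed surface of genus $g\ge2$, and let $\Pi$ be its pro-$p$ completion. The group $\Pi$ is slim [cf.\ \cite{MT}, Proposition 1.4].
An open subgroup $V\subset\Pi$ is the pro-$p$ completion of $V\cap\pi$, which is the fundamental group of a covering surface $\Sigma_V$. We put
\[
M(V)=\Aut^+(V\cap\pi)\subset\Comm(\Pi).
\]
By (M2), this group acts transitively on the nonzero vectors of $V/\Phi(V)$ and on the maximal subgroups of $V$.

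\begin{dfn}
A \emph{block} of a surface is a subsurface $R$ of genus $3$ with connected boundary.
Its mapping class group $\Mod(R)$ is perfect by (M1), and it will play the role of $\cA$.
\end{dfn}

The first lemma is the counterpart of Lemma \ref{lem:descent}.

\begin{lem}\label{lem:cyclic}
Let $\Sigma'\to\Sigma$ be a connected cyclic covering of degree $p$ of a closed surface of genus $h\ge4$, and suppose that it is trivial over a block $R$.
Let $c'$ be a lift of a nonseparating curve of $R$.
Then $\Mod(\Sigma')$ is generated by the Dehn twist about $c'$ and the classes of the homeomorphisms that cover homeomorphisms of $\Sigma$.
\end{lem}

\begin{proof}
Let $\cD$ be the subgroup so generated.
The covering is given by intersection with a nonzero class in $H_1(\Sigma\setminus R,\F_p)$.
This class lifts to a primitive integral class, so it is represented by a nonseparating simple closed curve $\gamma\subset\Sigma\setminus R$.

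Put $\eta=1/(h-1)$. All nonseparating curves are equivalent under homeomorphisms, so we may use the following model.
The surface $\Sigma$ is the torus $\R/\Z\times\R/\Z$ with $h-1$ handles inserted in small discs around the points $((j+\frac12)\eta,0)$, invariantly under translation by $(\eta,0)$. The curve $\gamma$ is $\{0\}\times\R/\Z$.
Then $\Sigma'$ is obtained in the same way from $\R/p\Z\times\R/\Z$.
Call the part of $\Sigma'$ over an interval $[j\eta,j\eta+1]$ a \emph{strip}.

The strip over $[0,1]$ is $\Sigma$ cut along $\gamma$. After a deck transformation, it contains $c'$ as a nonseparating curve.
A homeomorphism of this strip that fixes the boundary descends to $\Sigma$, and the result has a lift that restricts to the given homeomorphism.
Conjugating by these lifts, we see that $\cD$ contains the twists about all nonseparating curves of the strip.
By (M1), it contains every mapping class supported in the strip.
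Translation by $(\eta,0)$ lies in $\cD$, so the same holds for every strip.

The curve $\delta'=\R/p\Z\times\{\frac12\}$ is the full preimage of $\delta=\R/\Z\times\{\frac12\}$.
The twist about $\delta'$ is represented by a lift of the $p$-th power of the twist about $\delta$, so it lies in $\cD$.

Now view $\Sigma'$ as a chain of handles joined by segments of the horizontal axis.
The inserted handles come first, from left to right. The last handle is the ambient torus, with meridian $\{p\}\times\R/\Z$ and longitude $\delta'$.
Each Lickorish curve of this chain other than $\delta'$ lies in a strip, since a strip can contain any two consecutive inserted handles, or the last of them together with that meridian.
By (M3), we have $\cD=\Mod(\Sigma')$.
\end{proof}

\begin{prop}\label{prop:surfgen}
Suppose that $g\ge4$.
Let $\Lambda\subset\Comm(\Pi)$ be the finitely generated group generated by the $M(V)$ with $[\Pi:V]\le p$.
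Then $\Lambda$ contains $M(V)$ for every open subgroup $V$.
\end{prop}

\begin{proof}
Call $V$ \emph{good} if $\Lambda$ contains $M(V)$, and also $M(V')$ for some maximal subgroup $V'$ of $V$. By transitivity, it then contains $M(V')$ for all of them.
The group $\Pi$ is good. By transitivity again, it suffices to show that a good group $V$ has one good maximal subgroup.

Choose a block $R\subset\Sigma_V$.
As $\Sigma_V$ has genus at least $4$, there are two linearly independent characters $V\to\Z/p$ that vanish on $\pi_1R$.
Let $V_1,V_2$ be their kernels, and put $D=V_1\cap V_2$.
Let $\cD\subset\Mod(\Sigma_D)$ be the image of $\Lambda\cap M(D)$.
It contains the class of every homeomorphism that covers a homeomorphism of $\Sigma_{V_1}$ or of $\Sigma_{V_2}$.

The preimage of $R$ in $\Sigma_D$ consists of copies indexed by $V/D\cong(\Z/p)^2$.
The copies over one copy in $\Sigma_{V_1}$ form a row, and those over one copy in $\Sigma_{V_2}$ form a column.
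For $f,f'\in\Mod(R)$, the group $\cD$ thus contains the class that acts by $f$ on each copy in a row, and the class that acts by $f'$ on each copy in a column.
Their commutator acts by $[f,f']$ on a single copy and trivially elsewhere.
Since $\Mod(R)$ is perfect, $\cD$ contains every class supported on that copy.
Lemma \ref{lem:cyclic}, applied to $\Sigma_D\to\Sigma_{V_1}$, gives $\cD=\Mod(\Sigma_D)$.
As $D\cap\pi\subset M(\Pi)\subset\Lambda$, we obtain $M(D)\subset\Lambda$. So $V_1$ is good.
\end{proof}

\begin{thm}\label{thm:surface}
For every $g\ge2$, the group $\Pi$ is an open subgroup of an abstractly simple group in $\cS$.
\end{thm}

\begin{proof}
Suppose first that $g\ge4$. Put $L=\langle\Pi,\Lambda\rangle$, a compactly generated open subgroup of $\Comm(\Pi)$.
By Proposition \ref{prop:surfgen}, it contains every $M(V)$.
Let $N\ne1$ be a normal subgroup of $L$.

\begin{claim*}
Let $V\subset\Pi$ be open, with $N\cap V\not\subset\Phi(V)$. Then $N$ contains $V$, $M(V)$, and $M(V')$ for every maximal subgroup $V'$ of $V$.
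\end{claim*}

The image of $N\cap V$ in $V/\Phi(V)$ is nonzero and $M(V)$-invariant, so $N\cap V$ is dense in $V$.
Choose a block $R\subset\Sigma_V$, away from the base point, over which $\Sigma_{V'}$ is trivial.
Let $A\subset M(V')$ be the image of the mapping class group of one lift of $R$, and let $t\in(V\cap\pi)\setminus V'$.
Up to inner automorphisms of $V'$, the group $tAt^{-1}$ is supported on another lift of $R$. Hence $[A,tAt^{-1}]\subset V'$, and Lemma \ref{lem:normal}, (3), gives $A\subset N$.
Since $A$ contains a twist about a nonseparating curve, (M1) gives $M(V')\subset N$.
A twist of $\Sigma_V$ about a nonseparating curve of $R$ preserves $V'$, so it lies in $M(V')$. Thus $M(V)\subset N$ as well.

The elements $m(v)v^{-1}$, for $m\in M(V)$ and $v\in V$, now lie in $N$.
By (M2), their images include every $\Z_p$-multiple of every vector of a symplectic basis, so they generate the abelianization of $V$ as an abstract group.
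With Lemma \ref{lem:normal}, (2), this gives $V\subset N$, and the claim is proved.

By Lemma \ref{lem:normal}, (1), there is $1\ne u\in N\cap\Pi$.
The claim applies to the last term of the Frattini series of $\Pi$ that contains $u$. So $N$ contains an open subgroup.
If $N$ contains a maximal subgroup of an open subgroup $V$, then the claim applies to $V$.
By induction on the index it applies to $\Pi$, and hence $N=L$.

If $g\le3$, apply the above to an open normal subgroup $V$ with $\Sigma_V$ of genus at least $4$.
The resulting simple subgroup of $\Comm(V)=\Comm(\Pi)$ contains $V$ and $M(V)\supset\pi$. So it contains $\Pi=\pi V$.
\end{proof}

Recall that the infinite Demushkin groups are the pro-$p$ Poincar\'e duality groups of dimension $2$.
The \emph{orientation character} $\theta\colon D\to\Z_p^\times$ of such a group describes its action on the dualizing module
\[
I=\varinjlim_n\ \varinjlim_V\ H^2(V,\Z/p^n)^\vee\cong\Q_p/\Z_p,
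\]
where $V$ runs over the open subgroups and the maps in $V$ are dual to corestriction [cf.\ \cite{NSW}, Chapter III].
An open subgroup of index $m$ in a Demushkin group of rank $d$ is a Demushkin group of rank $2+m(d-2)$, with the restricted orientation character.

\begin{proof}[Proof of Theorem \ref{E}]
The first assertion is Theorem \ref{thm:surface}. Let $D$ be an infinite Demushkin group.

Suppose that $\theta$ has infinite image, and let $G$ be a tdlc group that shares an open subgroup with $D$.
The limit defining $I$ may be taken over the compact open subgroups of $G$, so $G$ acts on $I$.
The resulting homomorphism $G\to\Z_p^\times$ agrees with $\theta$ on an open subgroup. It is therefore continuous and nontrivial.
If $G$ were topologically simple, it would be abelian, which is impossible for a nondiscrete topologically simple tdlc group.

Suppose that $\theta$ has finite image.
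Then $\ker\theta$ is an open subgroup with trivial orientation character. By the classification of Demushkin groups \cite{Lab}, it has a presentation with the single relation $[a_1,b_1]\cdots[a_g,b_g]=1$.
If $D$ has rank at least $3$, then $g\ge2$, and Theorem \ref{thm:surface} applies.
If $D$ has rank $2$, then $\ker\theta\cong\Z_p^2$, whereas no group in $\cS$ has a solvable open subgroup \cite{Wil}.
\end{proof}

\begin{rem}
Let $K$ be a finite extension of $\Q_p$ containing the $p$-th roots of unity.
The Galois group of its maximal pro-$p$ extension is a Demushkin group, and its orientation character is the cyclotomic character.
By the proof above, it is not locally isomorphic to any topologically simple tdlc group, compactly generated or not.
In this respect it differs from a pro-$p$ surface group.
\end{rem}

\begin{rem}
Theorem \ref{D} reduces the problem for free products to the expansivity of one-ended groups.
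We do not know a general criterion for a one-ended pro-$p$ group to be expansive, or to be locally isomorphic to a group in $\cS$.
The two properties differ: the solvable groups $P_\lambda$ have the first and, by \cite{Wil}, lack the second.
\end{rem}

\end{document}
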